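# A Gorenstein–Walter theorem for groups of finite Morley rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple group of finite Morley rank with the Sylow 2-subgroup of $\mathrm{PGL}_2(\mathbb C)$. We prove that if the centraliser of an involution is soluble, then $G\cong\mathrm{PGL}_2(K)$. No minimality, inductive or tameness hypothesis is made. This eliminates the configuration CiBo$_2$ of Cherlin–Jaligot and Deloro–Jaligot, and proves the $A_1$ conjecture of Deloro and Wiscons. We also prove a case of the Feit–Thompson theorem in finite Morley rank.

## 1. Introduction

The Cherlin–Zilber conjecture asserts that infinite simple groups of finite Morley rank are algebraic. In characteristic not 2, even the recognition of $\mathrm{PGL}_2$ has been open. Write $S_0=\mathbb Z_{2^\infty}\rtimes\mathbb Z/2$ for the Sylow 2-subgroup of $\mathrm{PGL}_2(\mathbb C)$.

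**Previous results.** Extending Cherlin–Jaligot [CJ], Deloro and Jaligot [DJ] studied $N_\circ^\circ$-groups, in which $N^\circ(A)$ is soluble for every definable connected abelian $A\ne1$. They showed that a connected such group with Sylow 2-subgroup $S_0$ and soluble centralisers of involutions is either $\mathrm{PGL}_2(K)$ or of type CiBo$_2$. In the latter, $C^\circ(i)$ is an abelian Borel subgroup. This configuration remained open even for tame minimal simple groups.

Deloro and Wiscons [DW] formulated a closely related problem, the $A_1$ conjecture (Corollary C(3) below). Zamour [Za] and Altınel–Corredor–Deloro [ACD] proved it when the subgroup $C$ in its statement is not a Borel subgroup. In general, [ACD] obtained $\operatorname{rk}G=3\operatorname{rk}C$.

**New results.** Let $R(G)$ denote the connected soluble radical.

**Theorem A.** *Let $G$ be a connected group of finite Morley rank with Sylow 2-subgroup $S_0$. Suppose that $C_G^\circ(i)$ is soluble for an involution $i$. Then $G/R(G)\cong\mathrm{PGL}_2(K)$ for a definable algebraically closed field $K$ of characteristic not 2.*

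This is the analogue of the Gorenstein–Walter theorem [GW]. In finite groups with dihedral Sylow 2-subgroups, the solubility hypothesis is automatic by transfer and Feit–Thompson. Neither is available here.

**Theorem B.** *Let a four-group $V$ act definably on a connected group $G$ of finite Morley rank without involutions. If $C_G(v)$ is soluble for each involution $v\in V$, then $G$ is soluble.*

**Corollary C.** *Let $G$ be a connected group of finite Morley rank with no infinite elementary abelian 2-subgroup.*

1. *If $C_G^\circ(i)$ is soluble for every involution $i$, then either the Sylow 2-subgroups are divisible abelian or $G/R(G)\cong\mathrm{PGL}_2(K)$.*
2. *$G$ is not of type CiBo$_2$.*
3. *(The $A_1$ conjecture.) Suppose a definable connected $C<G$ meets its distinct conjugates trivially and has finite even index in its normaliser. Then $G\cong\mathrm{PGL}_2(K)$.*
4. *If $G$ is a minimal counterexample to the Cherlin–Zilber conjecture, its Sylow 2-subgroup is not $S_0$.*

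The other three configurations of [DJ] have connected Sylow 2-subgroups and are not eliminated here.

**Method.** When centralisers are virtually abelian, $G$ generically resembles a projective 3-space whose planes are the translates of the set of involutions. This is the group space of [Ba], used in [DW]. We do not complete this geometry. We put the involutions at infinity and add generic points by the parallelogram rule. The group chunk theorem then produces a $G$-module, which turns out to give the adjoint representation (§4). Sections 5–7 reduce to this case, using signalizer arguments in the style of Thompson, Bender and Burdges, and two rank counts.

## 2. Background

All groups have finite Morley rank, possibly with extra structure. Subgroups other than 2-subgroups are definable, as are actions. We write $d(x)$ for the definable hull of $x$ and $F(X)$ for the connected Fitting subgroup. We use the basic theory in [BN], including Zilber's indecomposability theorem, and the following facts.

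**(F1)** [BN; DJ, §2] Sylow 2-subgroups are conjugate and map onto those of quotients. Their connected component is a central product of a 2-torus and a group of bounded exponent. In a connected soluble group they are connected. A normal 2-torus of a connected group is central. A group without involutions is uniquely 2-divisible.

In (F2) and (F3), $X$ is connected with no infinite elementary abelian 2-subgroup.

**(F2)** Every 2-element of $X$ lies in a 2-torus [BBC, BC]. Centralisers of 2-tori are connected [AB]. For an involution $i\in X$, the group $C_X(i)/C_X^\circ(i)$ has exponent at most 2 [De].

**(F3)** [BN; DJ, §§3.2–3.3] Let a finite 2-group $A$ act on $X$. If $Y\trianglelefteq X$ is soluble and $A$-invariant, then $C_X^\circ(A)$ maps onto $C^\circ_{X/Y}(A)$. If $X$ has no involutions, $C_X(A)$ is connected. An involution with finite centraliser in $X$ inverts $X$.

**(F4)** Let $L=\mathrm{PGL}_2(K)$. Its proper connected subgroups are soluble [P2, Théorèmes 1, 4]. A connected group acting on $L$ induces inner automorphisms [BN, Theorem 8.4]. A perfect central extension of $L$ is $L$ or $\mathrm{SL}_2(K)$ [AC].

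We use Burdges' unipotence parameters, totally ordered as in [DJ, §2.3]. Each parameter $\tau$ determines a class of connected nilpotent groups, the $\tau$-groups. Let $U_\tau(X)$ be generated by the $\tau$-subgroups of $X$. For infinite $X$ there is a largest $\tau$ with $U_\tau(X)\neq1$, denoted $\rho(X)$. Put $\rho(1)=-\infty$. We need only these properties [Bu; Ch; DJ, §§2.3, 3.3].

- **(U1)** A connected nilpotent group is the central product of its subgroups $U_\tau$, and these are $\tau$-groups. The operator $U_\tau$ commutes with epimorphisms of connected soluble groups.
- **(U2)** If a $\tau$-group normalises a $\tau'$-group with $\tau'\preceq\tau$, their product is nilpotent. So they commute if $\tau'\prec\tau$.
- **(U3)** If $X$ is connected and soluble, then $X'U_{\rho(X)}(X)\le F(X)$, and its maximal $\tau$-subgroups are conjugate.
- **(U4)** If $Y<Q$ are $\tau$-groups, then $Y<U_\tau(N_Q(Y))$.
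- **(U5)** In (F3), if $X$ is a $\tau$-group, so is $C_X^\circ(A)$.

Finally, we often use an elementary observation.

**(C)** If an involution $v$ centralises or inverts $Y$, and $x$ normalises $Y$, then $[x,v]$ centralises $Y$. In particular, $x^2$ centralises $Y$ if $v$ inverts $x$.

## 3. Dihedral pairs

A *dihedral pair* $(G,V)$ is given by a group $GV$ with connected component $G$, where $V$ is a four-group and the Sylow 2-subgroups of $GV$ embed in $S_0$. If $X\le G$ is connected and $V$-invariant, $(X,V)$ is again a dihedral pair. By (F1) and (F2) there are three possibilities.

- $V\cap G=1$, and $G$ has no involutions.
- $|V\cap G|=2$, and the Sylow 2-subgroups of $G$ and $GV$ are $\mathbb Z_{2^\infty}$ and $S_0$.
- $V\le G$, and $G$ is non-soluble with Sylow 2-subgroup $S_0$.

In each case $GV$ has no subgroup $(\mathbb Z/2)^3$, and its four-subgroups are conjugate. Two involutions are $G$-conjugate exactly when they lie in the same coset of $G$.

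Let $u,v,w$ denote the involutions of $V$ in any order, and put
$$H=C_G^\circ(V),\quad C_v=C_G^\circ(v),\quad A_v=[C_v,u],\quad p_v=\operatorname{rk}C_v-\operatorname{rk}H.$$
By (F2), $H$ has no involutions. For an involution $x$, let $x^\perp$ be the set of other involutions of $GV$ commuting with $x$. Since four-subgroups are conjugate, $v^\perp$ is a finite union of $C_v$-orbits of rank $p_v$.

If $V\le G$, then (F1) and (F2) show that $v$ is the only involution of $C_v$, that $C_G(v)=C_v\rtimes\langle u\rangle$, and that $v^\perp=u^{C_v}$. Moreover $N_G(V)$ is transitive on $\{u,v,w\}$.

For distinct involutions $x,y$, let $D(x,y)$ be the group of elements of $Z(C_{GV}(xy))$ inverted by $x$. It contains $xy$ and is also inverted by $y$. Call $(x,y)$ *good* if $D(x,y)$ contains an involution $z$. If the pair is not good, $xy$ has a unique square root $s\in D(x,y)$, and $x^s=y$. So non-conjugate involutions form a good pair.

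For a good pair, $x^\perp\cap y^\perp$ has exactly one element, denoted $x\times y$, and it lies in $D(x,y)$. Indeed, if $x,y$ commute, this element is $xy$. Otherwise $z\in x^\perp\cap y^\perp$. Any element of this intersection commutes with $z$, so lies in $\{z,zx\}\cap\{z,zy\}=\{z\}$.

**Lemma 3.1.** *We have $\operatorname{rk}G=\operatorname{rk}H+p_u+p_v+p_w$. Hence $\operatorname{rk}v^G=p_u+p_w$ and $G=\langle C_u,C_v,C_w\rangle$. If $V\le G$, a generic pair of involutions is good.*

*Proof.* First let $V\le G$. We use the covariant map of [BBC]. Let $X$ be $G$ or $C_v$; in both cases $C_X(u)$ is disconnected. Let $\Gamma$ be the set of $g\in X$ for which $(u,u^g)$ is not good. For $g\in\Gamma$, let $s$ be the square root above, with $s=1$ if $u^g=u$. Then $s\in X$, since a subgroup of $C_G(v)$ without involutions lies in $C_v$.

The map $\zeta(g)=gs^{-1}\in C_X(u)$ satisfies $\zeta(cg)=c\zeta(g)$ for $c\in C_X(u)$. The preimages of the cosets of $C_X^\circ(u)$ therefore have equal rank, so $\Gamma$ is not generic in $X$. Thus generic pairs from $u^G$, and generic pairs from $v^\perp$, are good.

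If $V\not\le G$, choose $u,v$ non-conjugate. In every case, $(x,y)\mapsto x\times y$ is then defined on a generic subset of $u^G\times v^G$. Its image is $w^G$, because every four-subgroup covers $GV/G$, and its fibres have rank $2p_w$. So
$$\operatorname{rk}u^G+\operatorname{rk}v^G=\operatorname{rk}w^G+2p_w,$$
which is the formula. Applying it to $\langle C_u,C_v,C_w\rangle$ gives generation. ∎

**Lemma 3.2.**

(a) *A subgroup of $GV$ containing a generic subset of $w^G$ contains $w^G$.*

(b) *A connected $V$-invariant subgroup $X$ containing $C_u$ and $C_v$ contains $[G,w]$.*

(c) *If $p_w=0$, then $[G,u]\le C_v$, and $[G,u]$ commutes with $[G,v]$.*

*Proof.* (a) The normal core is a finite intersection of conjugates. As $w^G$ has degree 1, the core meets it.

(b) By Lemma 3.1, $\operatorname{rk}w^X=\operatorname{rk}w^G$. Apply (a) to $XV$.

(c) Here $\operatorname{rk}u^G=p_v=\operatorname{rk}u^{C_v}$. Apply (a) to $C_vV$, and then (C). ∎

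## 4. The abelian case

**Theorem 4.1.** *Let $(G,V)$ be a dihedral pair with $V\le G$ and $G$ simple. If $A_v$ is abelian, then $G\cong\mathrm{PGL}_2(K)$ with $\operatorname{char}K\ne2$.*

Pass to a saturated elementary extension and name the original structure by constants. This preserves simplicity and the results of §3, and the existence of a definable isomorphism descends. Genericity is over the constants unless parameters are specified.

Put $p=p_v$. The set $I$ of involutions has rank $2p$, each $z^\perp$ has rank $p$, and these sets have degree 1. Define $A_z$ for all $z\in I$ by conjugation. Each $x\in z^\perp$ inverts generators of $A_z$, hence inverts $A_z$, and $z^\perp=xA_z$.

### Step 1. Generic incidence

Let $B$ be a parameter set.

**(G1)** Let $a\in I$ be definable over $B$. Then $x\in I$ is generic over $B$ if and only if there is $e$, generic in $a^\perp$ over $B$, such that $x$ is generic in $e^\perp$ over $Be$. In that case $e=a\times x$.

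**(G2)** A pair $(a,b)\in I^2$ is generic if and only if $a,b$ are independent generics of $q^\perp$ over some generic $q\in I$. In that case $q=a\times b$.

In both statements, the forward direction follows from Lemma 3.1 and additivity of rank. The converse holds because the conditions determine a complete type.

**(G3)** Let $(a,b)\in I^2$ be a generic pair which is definable over $B$. If $e$ is generic in $a^\perp$ over $B$, then $e\times b$ is defined, generic in $b^\perp$ over $B$, and interdefinable with $e$ over $B$.

Indeed, $b$ is generic over $(a,e)$, so $l=e\times b$ is defined. The path $a\perp e\perp l\perp b$ has rank $5p$. The set of all such paths has rank $5p$ and degree 1, so the reversed path has the same type. Thus $e=l\times a$, and (G3) follows.

### Step 2. Generic elements

Let $\mathfrak p$ be the type of $g=xy$ for a generic pair $(x,y)\in I^2$, and put $z=x\times y$. By (G2), $z$ is generic and $g$ is generic in $A_z$ over $z$. Since $z\in Z(C(g))$ and the elements of $z^\perp$ invert $g$, the only involution of $C(g)$ is $z$. Write $z=\pi(g)$. In particular $\operatorname{rk}\mathfrak p=3p$.

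Let $g,g'$ be independent realisations of $\mathfrak p$, and put $q=\pi(g)\times\pi(g')$. Over $(\pi(g),\pi(g'))$, the elements $gq$ and $qg'$ are independent generics of $\pi(g)^\perp$ and $\pi(g')^\perp$. By rank they form a generic pair in $I^2$. So $gg'$ realises $\mathfrak p$.

Hence $\mathfrak p$ is the generic type of its stabiliser. That subgroup is normal, so equals $G$. We conclude that $\operatorname{rk}G=3p$, $H=1$ and $A_z=C^\circ(z)$. An involution inverting a generic $g$ commutes with $\pi(g)$, so
$$I\cap gI=\pi(g)^\perp.\tag{4.1}$$

Call the sets $bI$, for $b\in G$, *planes*. When $g^{-1}g'$ is generic, the *line* through $g$ and $g'$ is $gA_{\pi(g^{-1}g')}$. If $g=bx$ and $g'=by$ with $x,y\in I$, this line is $b\,\pi(xy)^\perp$ by (4.1). So a plane containing both points contains the line.

### Step 3. The parallelogram rule

*Let $g,h$ be independent generics of $G$. The line through $g,\pi(h)$ and the line through $h,\pi(g)$ meet in exactly one point $g\oplus h$. The pair $(g,g\oplus h)$ is generic and interdefinable with $(g,h)$. The involution $\pi(g)\times\pi(h)$ inverts $g$, $h$ and $g\oplus h$.*

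Take $(q,x,y)$ generic in $I^3$, and put $g=qx$, $h=qy$. Then $a=\pi(g)=q\times x$ and $b=\pi(h)=q\times y$ are independent generics of $q^\perp$, so $q=a\times b$. Thus $(g,h)$ is interdefinable with $(q,x,y)$. It has rank $6p$, so is a generic pair of $G^2$.

Put $\bar a=qa$, $\bar b=qb$ and $B=\{q,a,b\}$. By (G2), the pairs $(a,\bar b)$ and $(b,\bar a)$ are generic. By (G3), over $B$ the elements
$$l=x\times\bar b,\qquad m=y\times\bar a$$
are independent generics of $\bar b^\perp$ and $\bar a^\perp$, interdefinable with $x$ and $y$ respectively. By (G1), $(q,l,m)$ is a generic triple, and $l$ is generic over $(q,a)$. Our two lines are $q\,l^\perp$ and $q\,m^\perp$. They meet exactly in $qt$, where $t=l\times m$.

By (G3) for the pair $(\bar a,l)$, over $Bl$ the element $t$ is generic in $l^\perp$ and interdefinable with $m$. By (G3) for $(q,x)$, the element $l$ is generic in $x^\perp$ over $(q,x)$. Since $Bl$ is interdefinable with $(q,x,l)$, rule (G1) shows that $t$ is generic over $(q,x)$ and $l=x\times t$. Hence $(q,x,t)$ is a generic triple interdefinable with $(q,x,y)$. This proves the claim.

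### Step 4. Associativity

We first note:

$(*)$ *Let $(a,z)\in I^2$ be a generic pair, definable over $B$, and let $g$ be generic in $A_a$ over $B$. Then $g\in bI$ for some $b\in\operatorname{dcl}(Bg)$ which is generic in $A_z$ over $B$.*

To see this, put $e=a\times z$ and $x=eg$. Then $x$ is generic in $a^\perp$, so $e'=x\times z$ is generic in $z^\perp$ by (G3). Now $g=(ee')(e'x)$, and we take $b=ee'$.

Let $g_1,g_2,g_3$ be independent generics and $a_j=\pi(g_j)$. Put $z_1=a_2\times a_3$, and define $z_2,z_3$ cyclically. By (G2), $a_1=z_2\times z_3$, and cyclically, so $(z_1,z_2,z_3)$ is generic. Applying $(*)$ over $\{a_1,a_2,a_3\}$ gives a generic triple $(b_1,b_2,b_3)$ with $\pi(b_j)=z_j$ and $g_j\in b_jI$.

The three planes $b_jI$ have at most one common point. For if $b_1x$ is one, then by (4.1) $x$ lies in the singleton $\pi(b_1^{-1}b_2)^\perp\cap\pi(b_1^{-1}b_3)^\perp$.

Let $s=g_1\oplus g_2$. The plane $b_1I$ contains $g_1,a_2,a_3$, hence $s$, hence $s\oplus g_3$. The same holds for $b_2I$. The plane $b_3I$ contains $g_3$ and $\pi(s)\in z_3^\perp$, hence also $s\oplus g_3$. So $(g_1\oplus g_2)\oplus g_3$ is the common point of the three planes. This description is symmetric in the $g_j$, and $\oplus$ is commutative. Therefore $\oplus$ is generically associative.

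### Step 5. A module

The Weil–Hrushovski theorem [P1, Theorem 5.23] says that a generically associative and cancellative operation on a stationary type comes from a connected group. Thus there are a connected definable abelian group $W$ and a definable bijection $\lambda$, from the generic type of $G$ to that of $W$, with $\lambda(g\oplus h)=\lambda(g)+\lambda(h)$.

Conjugation preserves $\oplus$, and a generically additive bijection extends uniquely to an automorphism. So $G$ acts definably on $W$, with
$$c\,\lambda(g)=\lambda(cgc^{-1})\tag{4.2}$$
for $g$ generic over $c$. The action is nontrivial. Formula (4.2) in fact holds whenever $g$ and $cgc^{-1}$ are generic: apply it to $h$ and $g\oplus h$, for $h$ generic over $(c,g)$, and subtract.

By the last assertion of Step 3, inversion also preserves $\oplus$. It induces an automorphism $\epsilon$ of $W$ which commutes with $G$ and satisfies $\epsilon^2=1$. We claim that
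$$(q-\epsilon)(c-1)=0\qquad(q\in I,\ c\in A_q).\tag{4.3}$$

By conjugacy we may take $q$ generic. Let $g$ be generic over $(q,c)$. By $(*)$, $g\in bI$ for some $b\in A_q\cap\operatorname{dcl}(q,c,g)$. By rank, $g$ is generic in $bI$ over $(q,c,b)$.

Take $h$ generic in $qI$ over $(q,c,g)$. Then $(g,h)$ is a generic pair and $\pi(h)\in q^\perp\subseteq bI$. So $s=g\oplus h$ lies in $bI$, and it has rank $2p$ over $(q,c,g)$. Thus $(g,s)$ is a generic pair of $bI$ over $(q,c,b)$, and
$$\lambda(s)-\lambda(g)=\lambda(h)\in\ker(q-\epsilon).$$
As $c$ normalises $bI$, the pair $(cgc^{-1},s)$ has the same type over $(q,c,b)$. Subtracting gives $(c-1)\lambda(g)\in\ker(q-\epsilon)$, which proves (4.3).

Since $G$ is perfect, it acts nontrivially, hence faithfully, on some minimal connected section $X$ of the $G\times\langle\epsilon\rangle$-module $W$. After factoring out the finite group $C_X(G)$, we may assume that $X$ has no proper nonzero definable submodule. It does not have exponent 2, since a 2-torus would then centralise it by (F1). So $X$ is uniquely 2-divisible, and $\epsilon=\pm1$ on $X$.

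If $\epsilon=1$, then (4.3) with $c=q$ gives $2(1-q)=0$, which is false. So $\epsilon=-1$, and (4.3) says that $A_q$ centralises $X_q=C_X(q)$. By Lemma 3.1, $C_X(V)=0$. Hence $X=X_u\oplus X_v\oplus X_w$, with conjugate summands of rank at most $p$.

### Step 6. Linearisation

Let $E\subseteq\operatorname{End}(X)$ be the ring generated by $G$ and $\frac12$, and let $e=(1+u)/2$. There are $n_1,n_2,n_3\in G$ such that $1=\sum n_jen_j^{-1}$ is a sum of orthogonal idempotents. So $E\cong M_3(eEe)$. Since
$$eg_1g_2e=\sum_j(eg_1n_je)(en_j^{-1}g_2e),$$
the ring $eEe$ is generated by $e/2$ and the elements $ege$ with $g$ generic.

A generic $g$ lies in $A_uA_vA_u$. Indeed, $u\times u^g=v^a$ for some $a\in A_u$. Then $u^{ga^{-1}}=u^b$ for some $b\in A_v$, so $g\in A_u\langle v\rangle ba$.

Since $ae=ea=e$ for $a\in A_u$, we get $ege=ebe$ for some $b\in A_v$. As $u$ inverts $b$, we have $ebe=\frac12(b+b^{-1})e$, and $b+b^{-1}$ commutes with $e$. These elements commute with each other. So $eEe$ is commutative, and $E\cong M_3(Z(E))$.

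Nonzero elements of $Z(E)$ are automorphisms of $X$. Thus $X$ is a vector space over the fraction field $K$ of $Z(E)$. The matrix entries of the elements of $G$ form an infinite, uniformly definable family $\Phi\subseteq K$.

Fix $0\ne x\in X_u$. By indecomposability, sums of boundedly many elements of $\pm\Phi x$ include an infinite connected subgroup $Y$. By rank, $Kx$ is a finite sum of scalar multiples of $Y$. Hence $K$ and its action are definable, and $K$ is algebraically closed. The submodule $\sum n_jKx$ equals $X$. Therefore $G\le\mathrm{GL}_3(K)$ and $\operatorname{rk}K=\operatorname{rk}X_u\le p$.

Take $t\in A_v$ of order 4. On the plane $[X,v]$ we have $t^2=-1$ and $utu=-t$. So $t$ has two eigenlines there, exchanged by $u$. In a suitable basis, $A_v$ therefore consists of matrices $\operatorname{diag}(\alpha,\alpha^{-1},1)$. As $\operatorname{rk}A_v=p\ge\operatorname{rk}K$, it is the whole of this torus.

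The conjugates of $A_v$ generate $G$, so $G$ is Zariski closed. It is simple of rank $3\operatorname{rk}K$, hence is $\mathrm{PGL}_2(K)$. ∎

## 5. A minimal counterexample

Theorems A and B are contained in the following statement.

**Theorem 5.1.** *Let $(G,V)$ be a dihedral pair with every $C_v$ soluble. If $V\not\le G$, then $G$ is soluble. If $V\le G$, then $G/R(G)\cong\mathrm{PGL}_2(K)$ with $\operatorname{char}K\ne2$.*

Let $(G,V)$ be a counterexample of least rank. By (F1) and (F3), the hypotheses pass to quotients by soluble $V$-invariant normal subgroups without involutions.

Suppose $V\not\le G$, and let $1<Y<G$ be connected, normal and $V$-invariant. Then $Y$ is soluble. So is $G/Y$: use induction if $Y\cap V=1$, and $G=C_vY$ if $v\in Y$. Thus no such $Y$ exists. The centre of $G$ is finite without involutions, and we factor it out.

Suppose $V\le G$. A normal subgroup contains all the involutions or none. By induction, $R(G)=1$ and the normal subgroups without involutions are finite. By (F4) we may factor out the centre. The connected group $L=[G,v]$, which is generated by the involutions, then lies in every nontrivial normal subgroup. If $L<G$, induction and (F4) give $G=L\times C_G(L)$, which is impossible. So $G$ is simple.

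In both cases we now have $Z(G)=1$. Call a subgroup *local* if it is proper, connected and $V$-invariant. If $Y\neq1$ is local, so is $N^\circ(Y)$. By (F3), $C_v=HA_v$. By Lemma 3.2(b),
$$\text{no local subgroup contains two of the groups }C_v.\tag{5.1}$$

A local subgroup $X$ is non-soluble exactly when $V\le X$. In that case $X/R(X)\cong\mathrm{PGL}_2(K)$ for some $K$, and we put $\kappa_X=\rho(K_+)$. If one involution of such an $X$ centralises a normal subgroup of $X$, all of them do.

Put $\sigma=\rho(H)$ and $\rho_v=\rho(C_v)\succeq\sigma$. Note that $C_v\ne1$, since $G$ is non-abelian.

A *$\tau$-signalizer* is a $V$-invariant $\tau$-subgroup $Y$. By Lemma 3.1 and (U5), it is generated by the $\tau$-signalizers $C_Y^\circ(v)$. Call a local subgroup $X$ *$\tau$-regular* if all its $\tau$-signalizers lie in $R(X)$.

**Lemma 5.2.** *Let $X$ be a non-soluble local subgroup.*

(a) *If $\tau\prec\kappa_X$, then $V$ centralises every normal $\tau$-subgroup of $X$.*

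(b) *If $X$ is not $\tau$-regular, then $\tau\prec\kappa_X$.*

*Proof.* (a) By (U2), such a subgroup is centralised by $U_{\kappa_X}(X)$. By (U1), this normal subgroup covers $X/R(X)$, so it contains the involutions of $X$.

(b) A connected nilpotent subgroup of $\mathrm{PGL}_2(K)$ normalised by a four-group lies in a torus. So $K^\times$ has a nontrivial $\tau$-subgroup. This does not act nilpotently on $K_+$, and (U2) applies. ∎

**Lemma 5.3.** *Let $\tau\succeq\sigma$, let $X$ be a $\tau$-regular local subgroup, and put $E=\prod_{\tau'\succ\tau}U_{\tau'}(F(X))$. Then $C_E^\circ(V)=1$, the group $X$ has a largest $\tau$-signalizer $Q(X)$, and $X=E\,N_X^\circ(Q(X))$. If $\rho_v\preceq\tau$, then $C_X^\circ(v)$ normalises $Q(X)$.*

*Proof.* By (U5) and (F3), $C_E^\circ(V)=1$. Put $R=R(X)$ and $F=F(X)$, and let $P$ be a maximal $\tau$-subgroup of $R$. By (U1) and (U2), $PF/E$ is nilpotent and $U_\tau(PF/E)=PE/E$. Since $R'\le F$, we get $PE\trianglelefteq R$. By (U3), $E$ is therefore transitive on the maximal $\tau$-subgroups of $R$.

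The Sylow 2-subgroup of $E$ is central in $X$. So this action factors through a connected quotient $\bar E$ without involutions, and $C_{\bar E}(V)=1$ by (F3). Sylow's theorem in $\bar E\rtimes V$ and in its point stabilisers shows that $V$ has a fixed point, and that $C_{\bar E}(V)$ is transitive on the fixed points. Hence exactly one maximal $\tau$-subgroup $Q(X)$ of $R$ is $V$-invariant. The Frattini argument gives the factorisation.

Let $Y$ be a maximal $\tau$-signalizer of $X$. By what we just proved, applied in $N_R^\circ(Y)$, it is a maximal $\tau$-subgroup of $N_R^\circ(Y)$. By (U4) it is one of $R$, so $Y=Q(X)$.

Finally, if $\rho_v\preceq\tau$, then $C_E^\circ(v)=1$. By (F3), the centralisers of $v$ in $X$ and in $N_X^\circ(Q(X))$ then have the same rank. ∎

Call a signalizer $Y\ne1$ *admissible* if $V\not\le G$ or $Y\not\le H$.

**Lemma 5.4.** *Let $\tau\succeq\sigma$. An admissible $\tau$-signalizer lies in a unique maximal $\tau$-signalizer $Q$. If $C_Q^\circ(v)$ is admissible and $\rho_v\preceq\tau$, then $C_v\le N(Q)$.*

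*Proof.* By Lemma 5.2, $N^\circ(Y)$ is $\tau$-regular for every admissible $Y$. Suppose $Q_1\ne Q_2$ are maximal, with $Y=U_\tau(Q_1\cap Q_2)$ admissible and of largest possible rank. The groups $U_\tau(N_{Q_j}(Y))$ properly contain $Y$ and lie in $Q(N^\circ(Y))$. A maximal signalizer containing the latter must then equal both $Q_1$ and $Q_2$, a contradiction.

For the second claim, put $Y_0=Q(C_v)$ and $Y_{j+1}=Q(N^\circ(Y_j))$. By uniqueness and (U4), these groups increase to $Q$. By Lemma 5.3, $C_v$ normalises each of them. ∎

Number the involutions of $V$ so that $\rho_1\succeq\rho_2\succeq\rho_3$, writing $C_j$, $A_j$, $p_j$ accordingly. We say that we are in the *heavy case* if $\rho_2\succ\sigma$.

If $V\not\le G$, we are in the heavy case. Otherwise Lemma 5.4, applied to $U_\sigma(H)$, would put $C_2$ and $C_3$ in one local subgroup.

Let $P_v$ be the set of $a\in G$ with $a^2\neq1$ which are centralised by $v$ and inverted by $u$. An element centralised by $v$ and inverted by $u$ lies in $P_v\cup V$. For $a\in P_v$, the group $C^\circ(a)$ is local and does not contain $V$, so it is soluble.

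In the heavy case, put $U_m=U_{\rho_m}(C_m)$ and $M_m=N^\circ(U_m)$ for $m=1,2$. By (U5), the involutions of $V$ other than $v_m$ invert $U_m$. So $U_m\le A_m$, the group $U_m$ meets $P_m$, and $M_m$ is soluble.

**Lemma 5.5.** *In the heavy case, the following hold for $m=1,2$.*

(a) *If $X\ge U_m$ is soluble and local, then $U_{\rho(X)}(X)=U_m$ and $\rho(X)=\rho_m$. In particular $N(X)\le N(U_m)$.*

(b) *If $u\ne v_m$ and $b\in P_u$ commutes with some $a\in P_m$, then $b\in d(b^2)$ and $b$ centralises $U_m$.*

(c) *No element of $P_1$ commutes with an element of $P_2$.*

*Proof.* We first prove (a) for $m=1$. Let $Q$ be the maximal $\rho_1$-signalizer containing $U_1$. By Lemma 5.4 and (5.1), $C_Q^\circ(v_2)=C_Q^\circ(v_3)=1$, so $Q=U_1$. Since $U_{\rho(X)}(X)$ is a signalizer, $\rho(X)\preceq\rho_1$, and (a) follows.

Next, (a) implies (b) for the same $m$. An involution in $d(a)$ would lie in $V$ and centralise both $a$ and $b$, which is impossible. So $a\in d(a^2)$, and likewise $b\in d(b^2)$. Since $a$ normalises $U_m$, it centralises it by (C). By (a) for $C^\circ(a)$, the element $b$ normalises $U_m$. It too centralises $U_m$ by (C).

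For (c), suppose that $a\in P_1$ and $b\in P_2$ commute. Then $b$ centralises $U_1$ by (b), and $U_2$ by (C). So $U_2\le C^\circ(b)\le M_1$. Hence $U_2=[U_2,v_1]$ centralises $U_1$. Now (a) gives $M_2\le M_1$, against (5.1).

Finally we prove (a) for $m=2$. Put $Y=U_{\rho(X)}(X)$. If $\rho(X)\succ\rho_2$, then $Y\le C_1$ is inverted by $v_2$. By (C) it commutes with $U_2$, against (c). So $Y$ lies in the maximal $\rho_2$-signalizer $Q\ge U_2$.

By Lemma 5.4 and (5.1), $C_Q^\circ(v_3)=1$. By Lemma 3.2(c), $U_2\le[Q,v_1]$ commutes with $C_Q^\circ(v_1)\le[Q,v_2]$. So $C_Q^\circ(v_1)=1$ by (c), and $Q=U_2$. ∎

## 6. The case $V\not\le G$

We are in the heavy case, so $p_1,p_2>0$.

**Step 1: $p_1=p_2<p_3$.** Let $v=v_m$ with $m\in\{1,2\}$, and let $u\ne v$ have $p_u>0$. For generic $x\in v^{C_u}$, we claim that $vx\in P_u$ commutes with no element of $P_v$.

If $u\ne v_3$, this is Lemma 5.5(c). If $u=v_3$ and the claim fails, Lemmas 5.5(b) and 3.2(a) give $A_3\le M_m$. Then $C_3=HA_3\le M_m$, against (5.1).

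If $y\in u^{C_v}$ commutes with such an $x$, then $uy$ commutes with $vx$, so $y\in V$. The pairs $(u^c,x^c)$, with $x$ as above and $c\in C_v$, therefore project with finite fibres to their second coordinate. Hence
$$p_u+p_v\le\operatorname{rk}v^{C_uC_v}\le\operatorname{rk}v^G=p_u+p_w.$$
Taking $u\ne v_3$ gives $p_1,p_2\le p_3$. Taking $u=v_3$ then gives $p_1=p_2$. Call this common value $p$.

Suppose $p_3=p$. We argue as in [DJ, Proposition 7]. Choose $v\in\{v_1,v_2\}$ outside $G$. Both $v^{C_uC_v}$ and $v^{C_wC_v}$ are generic in $v^G$. So there are $y\in u^{C_v}$ and $y'\in w^{C_v}$ such that $y^\perp\cap y'^\perp$ contains an element besides $v$. But $y,y'$ lie in different cosets of $G$, so they form a good pair. This is a contradiction.

**Step 2: a partial linear space.** By (C), $[C^\circ_{M_1}(v_2),v_1]$ centralises $U_1$, so it is trivial by Lemma 5.5(c). Lemma 3.2(c), applied in $M_1$, gives
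$$A_1\le[M_1,v_3]\le C_1.\tag{6.1}$$
By Lemma 5.5(b), an element of $P_3$ commuting with an element of $P_1$ normalises $[M_1,v_3]$. By (C), it centralises $A_1$.

Call the elements of $v_3^G$ *points*; they form a set of rank $2p$. By (6.1) and (F3),
$$\ell:=v_3^{A_1}=v_3^{C_1}=v_3^{M_1}.$$
This set has rank $p$. Call its $G$-conjugates *lines*. The stabiliser of $\ell$ normalises $\langle\ell\ell\rangle=A_1$, so it lies between $M_1$ and $N(U_1)$.

We claim that distinct lines share at most one point. It suffices to consider $\ell$ and $\ell^c$ with $c\in C_G(v_3)$. Suppose they share a point $y\ne v_3$. Then $a=v_3y$ commutes with $b=v_1v_1^c$.

Suppose $b\ne1$. If $a$ is an involution, then $a=v_1$; if $b$ is one, then $b=v_3$. Either possibility forces the other, and hence $V\le G$. So $a\in P_1$ and $b\in P_3$, and $b$ centralises $A_1$.

Thus, whether or not $b=1$, the involution $v_1^c$ centralises $A_1$. This gives $\ell\subseteq\ell^c$, and by symmetry $\ell=\ell^c$.

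**Step 3: too many invariant lines.** The distinct lines $\ell^c$ with $c\in C_3$ meet only in $v_3$. So $C_3/(C_3\cap M_1)$ has rank at most $p<p_3$. Consequently
$$B=[(C_3\cap M_1)^\circ,v_1]\neq1.$$
By (6.1) and (C), $B$ centralises $A_1$.

Let $E$ be the last term of the derived series of $C_3$ not contained in $M_1$. Since $H\le M_1$, the abelian group $E/(E\cap M_1)^\circ$ is inverted by $v_1$. By (C), $[B,E]\le M_1$. So $B$ stabilises every line in the family
$$\mathcal L=\{\ell^{da}:d\in E\setminus N(U_1),\ a\in A_1\}.$$
Each such line meets $\ell$ in exactly one point, and infinitely many pass through each point of $\ell$. Thus $\operatorname{rk}\mathcal L>p$, and the incident point–line pairs for $\mathcal L$ have rank greater than $2p$.

The pairs whose point lies on only one line of $\mathcal L$ have rank at most $2p$. So for some $\ell^g\in\mathcal L$, with $g=da$, the generic points of $\ell^g$ lie on a second line of $\mathcal L$. These points are fixed by $B$, by Step 2. By Lemma 3.2(a), $B$ centralises $\ell^g$, hence $A_1^g$.

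The soluble local subgroup $C^\circ(B)$ now contains both $U_1$ and $U_1^g$. Lemma 5.5(a) gives $g\in N(U_1)$, a contradiction. ∎

## 7. The case $V\le G$

Here $G$ is simple. By Theorem 4.1, $A_v$ is non-abelian, so $H\ne1$. The $\rho_v$ are all equal, as are the $p_v=p$. Put $H_\sigma=U_\sigma(H)$ and $M=N^\circ(H_\sigma)$. Let $Q_v\ge H_\sigma$ be the largest $\sigma$-signalizer of $C_v$.

**Lemma 7.1.** *The group $M$ is non-soluble. If $X$ is a non-soluble local subgroup with $\kappa_X=\kappa_M$, then $R(X)\le H$.*

*Proof in the heavy case.* We first show that $V$ centralises any local subgroup $Y$ without involutions for which $N(Y)\cap N(V)$ is transitive on $\{u,v,w\}$.

If not, let $E$ be the last term of the derived series of $Y$ not centralised by $V$. By transitivity and Lemma 3.1, there are $a\in E\cap P_1$ and $b\in E\cap P_2$. Both centralise $E'$ by (C). Hence
$$[a,b]=[a,b]^{v_2}=[a^{-1},b]=[a,b]^{-1}.$$
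So $[a,b]=1$, against Lemma 5.5(c).

Taking $Y=R(X)$ gives $R(X)\le H$ for every non-soluble local $X$.

Suppose $M$ is soluble. Being $N(V)$-invariant, it has no involutions, so $M=H$. Then $Q_v=H_\sigma$ by (U4). Lemma 5.3 gives $C_v=EH$, with $E$ normal and inverted by $u$. So $A_v\le E$ is abelian, a contradiction.

*Proof when $\rho_v=\sigma$.* Every $\sigma$-signalizer is centralised by an involution of $V$. Otherwise a maximal one $Q$ would have two admissible subgroups $C_Q^\circ(v)$, against Lemma 5.4 and (5.1).

Now $Q_v=U_\sigma(C_v)$ is normal in $C_v$, so $Q_v>H_\sigma$ by symmetry and (5.1). By (U4), each of the three signalizers $U_\sigma(N_{Q_v}(H_\sigma))$ of $M$ is centralised by just one involution of $V$, namely $v$. They therefore lie in no common signalizer.

By Lemmas 5.3 and 5.2(b), $M$ is non-soluble and $\kappa_M\succ\sigma$. All nontrivial signalizers have parameter at most $\sigma$. So for $X$ as in the statement, $V$ centralises $F(X)$ by Lemma 5.2(a). By (C) and (U3),
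$$[R(X),V]\le C^\circ_{R(X)}(F(X))\le F(X).$$
Then (F3) gives $R(X)\le H$. ∎

Four-subgroups of $\mathrm{PGL}_2$ are self-centralising, so $R(M)=H$. The subgroup $L$ generated by the involutions of $M$ is perfect and centralises $H$. By (F4),
$$M=L\times H,\qquad L\cong\mathrm{PGL}_2(K).$$
If $L\le X<G$ with $X$ connected, then $L$ maps isomorphically onto $X/R(X)$ by (F4). So $\kappa_X=\kappa_M$, and Lemma 7.1 shows that
$$\text{every proper connected subgroup containing }L\text{ lies in }M.\tag{7.1}$$
In particular $N^\circ(L)=M$, and $C^\circ(y)\le M$ for $1\ne y\in H$.

Put $C=C_v$, $F=F(C)$, $T=C_L^\circ(v)\cong K^\times$ and $f=\operatorname{rk}K$. Then $(C\cap M)^\circ=T\times H$, and $G/M$ has rank $3(p-f)>0$. We obtain incompatible bounds on $p-f$.

**The upper bound.** As $A_v$ is non-abelian, $H_1=C^\circ_{A_v}(u)$ is nontrivial. Since $u$ inverts $A_v/A_v'$, we have $H_1\le A_v'\le F$.

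Let $Z$ be maximal among the connected normal subgroups of $C$ inverted by $u$. Then $Z<F$. By (C), $A_v$ centralises $Z$. Hence $Z\le C_C^\circ(H_1)\le T\times H$, and so $Z\le T$. In particular $Z$ is central in $C=HA_v$.

Define $Y$ by $Y/Z=Z^\circ(F/Z)$. By maximality of $Z$, the group $Y_0=C_Y^\circ(u)$ is nontrivial. It is normal in $H$, so $N^\circ(Y_0)=M$ by (7.1). Put
$$e=\operatorname{rk}Y-\operatorname{rk}(Y\cap M).$$

For $1\ne y\in Y_0$, the map $x\mapsto[y,x]$ is a homomorphism $Y\to Z\le T$. Its kernel contains the central Sylow 2-subgroup of $Y$. Its image thus has no involutions, and has rank less than $f$. Since $C_Y^\circ(y)\le M$, we get
$$e<f.\tag{7.2}$$

By (F3), $(Y\cap M)^\circ\le T\times Y_0$. So $\operatorname{rk}Y\le e+f+\operatorname{rk}Y_0$.

If $1\neq y\in Y_0\cap Y_0^g$, then $L^g\le C^\circ(y)\le M$, so $g\in N(L)$. A nontrivial element therefore lies in only finitely many conjugates of $Y_0$. It follows that the $C$-conjugates of $Y_0$ cover a subset of $Y$ of rank $p-f+\operatorname{rk}Y_0$. Hence
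$$p-f\le e+f.\tag{7.3}$$

**The lower bound.** Let $\Omega$ be the set of $G$-conjugates of $Y_0$. It has rank $3(p-f)$. Let $\Delta$ consist of its members, other than $Y_0$, which lie in $T\times Y_0$.

The set $\Delta$ is nonempty and has rank at least $e$. If $e>0$, use the $Y$-conjugates of $Y_0$, which lie in $ZY_0$. If $e=0$, then $Y\le T\times Y_0$, and any other $C$-conjugate of $Y_0$ will do.

Each member of $\Delta$ projects onto a nontrivial connected subgroup of $T$. So each member of $\Delta^L$ determines a maximal torus of $L$. Consider the pairs $(Y_1,Y_2)$ from $\Delta^L$ whose tori have no common fixed point on $\mathbb P^1(K)$. These pairs form a set of rank at least $2(2f+e)$.

For such a pair, the projection of $\langle Y_1,Y_2\rangle$ to $L$ is connected and fixes no point of $\mathbb P^1(K)$. It is therefore non-soluble, and equals $L$ by (F4). As $H$ is soluble, $L$ is the last term of the derived series of $\langle Y_1,Y_2\rangle$. So the pair determines $L$.

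Conjugating by $G$, we obtain a subset of $\Omega^2$ of rank at least $3(p-f)+4f+2e$. With (7.3), this gives
$$4f+2e\le3(p-f)\le3e+3f.$$
So $f\le e$, contradicting (7.2). This proves Theorem 5.1, and with it Theorems A and B. ∎

## 8. Proof of Corollary C

**(1)** We follow [DJ, Proposition 1]. Suppose a 2-element $\zeta$ normalises a maximal 2-torus $T$ and $C_T(\zeta)$ is infinite. The centraliser of $C_T^\circ(\zeta)$ is connected and soluble, and contains $T\langle\zeta\rangle$. So $\zeta\in T$ by (F1).

Now let $S$ be a Sylow 2-subgroup with $T=S^\circ<S$. Choose $\zeta\in S\setminus T$ with $\zeta^2\in T$. By the above, $\zeta$ inverts $T$, so it centralises $\Omega=\{t\in T:t^2=1\}$. By (F2) and Sylow's theorem in $C(\zeta)$, the group $\Omega$ normalises a maximal 2-torus $T_1$ containing $\zeta$.

No involution $i\in\Omega$ lies in $T_1$, since otherwise $T\langle\zeta\rangle\le C^\circ(i)$, against (F1). So all involutions of $\Omega$ invert $T_1$. This forces $|\Omega|=2$, and also $\zeta^2\in\Omega\cap T_1=1$. Since $S/T$ acts faithfully on $T\cong\mathbb Z_{2^\infty}$, it has order 2. Thus $S\cong S_0$, and Theorem A applies.

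**(2)** A group of type CiBo$_2$ satisfies the hypotheses of Theorem A and has $R(G)=1$. But in $\mathrm{PGL}_2(K)$ the group $C^\circ(i)$ is not a Borel subgroup.

**(3)** By [DW, Proposition 1], the Sylow 2-subgroup is $S_0$, and $C=C^\circ(i)$ is abelian and inverted by an involution. So $H=1$ and $p=\operatorname{rk}C$. By Theorem A, $G/R(G)\cong\mathrm{PGL}_2(K)$; put $f=\operatorname{rk}K$. Then $R(G)$ has rank $3(p-f)$ and $R(G)\cap C$ has rank $p-f$.

If $R(G)\ne1$, the conjugates of $R(G)\cap C$ cover a subset of $R(G)$ of rank $2p+(p-f)>3(p-f)$. This is impossible.

**(4)** Suppose the Sylow 2-subgroup is $S_0$. Then that of $C^\circ(i)$ is $\mathbb Z_{2^\infty}$, so $C^\circ(i)$ has no simple algebraic section. By minimality it is soluble, and Theorem A applies. ∎
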